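\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A dimension-free correlation inequality for every symmetric log-concave measure}
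\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $C$ such that, for every even log-concave probability measure $\mu$ on $\R^n$ and all symmetric convex sets $A_1,\dots,A_m\subset\R^n$,
\[
    \mu\big(C\cdot(A_1\cap\dots\cap A_m)\big)\ge \mu(A_1)\cdots\mu(A_m).
\]
The constant depends neither on the dimension nor on the number of sets. Thus the Gaussian correlation inequality holds inside every symmetric convex body, up to a dilation which cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. Royen's Gaussian correlation inequality \cite{Royen14} states that
\begin{equation}\label{eq:gci}
    \gamma_n(A_1\cap\dots\cap A_m)\ge\gamma_n(A_1)\cdots\gamma_n(A_m)
\end{equation}
for all symmetric convex sets $A_1,\dots,A_m$. It allows one to impose many convex constraints at once and to pay only the sum of their separate costs, whatever the dependence between them. Letwin and Mikulincer \cite{LM26} recently used this to answer V.~Milman's question on subgaussian directions in convex bodies. They control each moment of a marginal on a symmetric convex set of directions, and \eqref{eq:gci} joins these estimates without the logarithmic loss of earlier arguments. The method was developed further in \cite{GPT26}.

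Questions of this type ask how much of the behavior of $\gamma_n$ survives when it is replaced by the uniform measure on a convex body. It is natural to ask this of \eqref{eq:gci} itself. Taken literally, the inequality fails already for the uniform measure on a square (see Section~\ref{sec:4}). We show that a bounded dilation is all that is missing.

\begin{theorem}\label{thm:main}
There is an absolute constant $C\ge1$ with the following property. Let $\mu$ be an even log-concave probability measure on $\R^n$, and let $A_1,\dots,A_m\subset\R^n$ be symmetric convex Borel sets. Then
\begin{equation}\label{eq:main}
    \mu\Big(C\cdot\bigcap_{j=1}^m A_j\Big)\ge\prod_{j=1}^m\mu(A_j).
\end{equation}
In particular, if $K\subset\R^n$ is a symmetric convex body of volume one, then
\[
    \Big|K\cap C\cdot\bigcap_{j=1}^m A_j\Big|\ge\prod_{j=1}^m|K\cap A_j|.
\]
\end{theorem}

Only the sets are dilated in \eqref{eq:main}, and the right-hand side is the exact product. The theorem therefore has content when the sets have measure close to one, when their measure is exponentially small, and at all scales in between. The case $m=2$ does not give the general case, because iterating it would make the dilation grow with $m$.

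Inequality \eqref{eq:gci} has a long history. Khatri \cite{Khatri67} and \v{S}id\'ak \cite{Sidak67} proved it for slabs. Before Royen's work, Schechtman, Schlumprecht and Zinn \cite{SSZ98} proved it for two sets with a dilation by $\sqrt2$, and Li \cite{Li99} found a variant that became a standard tool for small-ball probabilities. Those two proofs rotate a pair of independent Gaussian vectors, an operation with no counterpart for convex bodies. Eskenazis, Nayar and Tkocz \cite{ENT18} extended \eqref{eq:gci} to Gaussian mixtures, and Nakamura and Tsuji \cite{NT25} replaced the symmetry of the sets by a condition on their barycenters. Other measures satisfying the exact inequality are studied in \cite{LP99}.

For a general convex body, the two obvious approaches both depend on the dimension. The volumetric inequality $|A|\,|B|\le|A+B|\,|A\cap B|$ loses a factor $2^n$. Comparison with a Gaussian vector loses a factor $\sqrt{\log n}$ in each direction, even for the expectation of a single norm \cite{EL14,BK25,Bizeul26}. We know of no earlier dimension-free form of \eqref{eq:main} for general log-concave measures, even for two sets.

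As a first consequence, the selection step of \cite{LM26}, which finds a long vector obeying many constraints, can be carried out with any even isotropic log-concave measure in place of $\gamma_n$.

\begin{corollary}\label{cor:norms}
Let $X$ be an even log-concave random vector in $\R^n$, and let $\|\cdot\|_1,\dots,\|\cdot\|_m$ be seminorms with $\E\|X\|_j\le1$ for every $j$. Then, for all $t\ge1$,
\[
    \PP\Big(\max_{j\le m}\|X\|_j\le Ct\Big)\ge\exp(-me^{-t}).
\]
If $X$ is also isotropic, then some $x$ in its support satisfies $|x|\ge c\sqrt n$ and $\max_j\|x\|_j\le C\log(e+m/n)$.
\end{corollary}

One step of the proof is a Gaussian tail estimate. Although a linear functional on a convex body may have only exponential tails, the lower tail of an even convex function is always Gaussian.

\begin{theorem}\label{thm:lower}
Let $X$ be an even isotropic log-concave random vector in $\R^n$, and let $F:\R^n\to\R$ be even, convex and $1$-Lipschitz. Then, for all $t>0$,
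\[
    \PP\big(F(X)\le\E F(X)-t\big)\le e^{-ct^2}.
\]
\end{theorem}

For the Euclidean norm this is closely related to the small-ball estimate of \cite{Bizeul25}. Lower deviations of convex functions of a Gaussian vector are studied in \cite{PV18}, and we refer to \cite{Zhang26} for recent work on the moments of norms of log-concave vectors.

Our proofs use two deep results as black boxes: the slicing theorem \cite{KL25,Bizeul25} and the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL26,BaK26}. We do not use \eqref{eq:gci}, and we make no attempt to optimize $C$.

\subsection{Overview of the proof}\label{subsec:overview}
Suppose that $\mu$ is isotropic, and write $p_j=\log(1/\mu(A_j))$. We replace the constraints $x\in A_j$ by the soft weight
\[
    \exp\Big(-\frac\lambda2\sum_j\dist(x,rA_j)^2\Big),
\]
and let $\lambda$ increase from a small constant to infinity.

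For small $\lambda$, Jensen's inequality shows that the costs of the soft constraints add. We prove that $\E\dist(X,A_j)^2\le Cp_j$ for $X\sim\mu$, so the initial cost is at most $\sum_jp_j$.

Increasing $\lambda$ raises the cost, while increasing the radius $r$ lowers it. Let $D_j$ be the vector from the nearest point of $rA_j$ to a random point of the weighted measure. The two rates of change are governed by $\E|D_j|^2$ and $\E h_{A_j}(D_j)$, where $h_{A_j}$ is the support function. The central estimate is
\begin{equation}\label{eq:key-intro}
    \E|D_j|^2\le C(1+\lambda)^{-1/3}\,\E h_{A_j}(D_j).
\end{equation}
It holds for each $j$ separately, whatever the other constraints are. Consequently the cost does not increase along a path with $r'(\lambda)=C\lambda^{-1}(1+\lambda)^{-1/3}$. This function is integrable at infinity, so the constraints become hard after a bounded dilation.

To prove \eqref{eq:key-intro} we write $D_j$ as a martingale by stochastic localization, and test it against the logarithmic Laplace transform of a measure carried by $A_j$. By the slicing theorem, the Hessian of that transform is bounded below outside a subspace whose dimension is controlled by $h_{A_j}$ itself.

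Two further devices are needed. First, we keep the covariance of the weighted measure bounded by inserting an optimal Gaussian factor, so that the Poincar\'e inequality applies along the whole path. Second, \eqref{eq:key-intro} requires $A_j$ to be thick in every direction. We treat the thin directions by changing the Euclidean structure for each set. This costs a log-determinant, which $p_j$ pays for with coefficient one.

\subsection{Conventions}\label{subsec:conventions}
The letters $c,C,C_1,\dots$ stand for positive absolute constants, and the values of $c$ and $C$ may differ between occurrences. We write $|x|$ for the Euclidean norm, $|A|$ for volume, $B_2^n$ for the unit ball and $P_E$ for the orthogonal projection onto $E$. The symbol $\preceq$ denotes the usual order on symmetric matrices. For $N\succ0$ we put $|x|_N^2=\inner{N^{-1}x}{x}$, and $\dist_N$ is the corresponding distance.

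\section{Preliminaries}\label{sec:2}

\subsection{Log-concave measures}\label{subsec:lc}
Unless stated otherwise, a log-concave measure is a probability measure with a log-concave density. It is isotropic if it is centered and its covariance matrix is $\Id$. By the Pr\'ekopa--Leindler inequality, marginals of log-concave functions are log-concave. An even log-concave function attains its maximum at the origin. See \cite{BGVV14} for these facts.

\begin{theorem}[\cite{BKL26,BaK26}]\label{thm:kls}
There is an absolute constant $C_P\ge1$ such that every log-concave measure $\pi$ and every locally Lipschitz $g\in L^2(\pi)$ satisfy
\[
    \Var_\pi(g)\le C_P\,\|\Cov(\pi)\|_{\op}\int|\nabla g|^2\,d\pi.
\]
\end{theorem}

\begin{theorem}[\cite{KL25,Bizeul25}]\label{thm:slicing}
There is an absolute constant $L\ge1$ such that every log-concave probability density $\varphi$ on $\R^d$ with covariance matrix $\Sigma$ satisfies $\sup\varphi\le L^d(\det\Sigma)^{-1/2}$.
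\end{theorem}

We also use the fact that a density on $\R^d$ with covariance $\Sigma$ has differential entropy at most $\frac12\log\det(2\pi e\Sigma)$. In particular, an isotropic density has supremum at least $(2\pi e)^{-d/2}$.

\subsection{Squared distance functions}\label{subsec:dist}
Let $A$ be a closed symmetric convex set, and put $f_r(x)=\frac12\dist(x,rA)^2$ for $r>0$. This function is even and convex. Its gradient is $x$ minus the nearest point of $rA$, so $\nabla f_r$ is odd and $1$-Lipschitz, and $|\nabla f_r|^2=2f_r$. If $A$ is bounded and $h_A(y)=\sup_{a\in A}\inner{a}{y}$, then
\[
    f_r(x)=\max_y\Big\{\inner xy-rh_A(y)-\tfrac12|y|^2\Big\}.
\]
The unique maximizer is $y=\nabla f_r(x)$. Hence
\begin{equation}\label{eq:dr}
    \partial_rf_r(x)=-h_A(\nabla f_r(x)).
\end{equation}

The next lemma is a form of the Brascamp--Lieb variance inequality \cite{BL76}.

\begin{lemma}\label{lem:bl}
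Let $\lambda>0$, and let $\pi$ have density proportional to $e^{-\lambda f_r}w$, where $w$ is an integrable log-concave function. Then the covariance matrix of $\nabla f_r$ under $\pi$ is at most $\lambda^{-1}\Id$.
\end{lemma}

\begin{proof}
Write $f=f_r$. The function $J(z)=\int e^{-\lambda f(x+z)}w(x)\,dx$ is log-concave. Since $f(x+z)\le f(x)+\inner{\nabla f(x)}{z}+|z|^2/2$, we have
\[
    \int e^{-\lambda\inner{\nabla f}{z}}\,d\pi\le e^{\lambda|z|^2/2}\,\frac{J(z)}{J(0)}.
\]
Multiply this by the same inequality for $-z$ and use $J(z)J(-z)\le J(0)^2$. Expanding to second order at $z=0$ gives $\lambda^2\Var_\pi\inner{\nabla f}{z}\le\lambda|z|^2$.
\end{proof}

\subsection{Random translates}\label{subsec:translates}
We write $H(\cdot\,|\,\cdot)$ for relative entropy and $I(X;Y)$ for mutual information. If $G$ is an independent standard Gaussian vector and $Y=X+N^{1/2}G$, then the entropy bound above gives
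\begin{equation}\label{eq:channel}
    I(X;Y)\le\tfrac12\log\det\big(\Id+N^{-1}\Cov(X)\big).
\end{equation}
The following lemma is the source of additivity in our argument. Its proof is a random coding argument; compare the randomly centered balls of \cite{DL05}.

\begin{lemma}\label{lem:translates}
Let $X\sim\mu$ be even and log-concave, and let $U_1,\dots,U_m:\R^n\to[0,\infty)$ be even convex functions. For each $j$, let $Y_j$ be a random vector coupled with $X$. Then
\[
    -\log\int e^{-\sum_jU_j}\,d\mu\le\sum_{j=1}^m\Big(I(X;Y_j)+\E U_j(X-Y_j)\Big).
\]
\end{lemma}

\begin{proof}
The function $(y_1,\dots,y_m)\mapsto\int\exp(-\sum_jU_j(x-y_j))\,d\mu(x)$ is even and log-concave, so it is largest at the origin. Average it over independent points $y_j\sim\eta_j$, where $\eta_j$ is the law of $Y_j$. With $u_j(x)=\int e^{-U_j(x-y)}\,d\eta_j(y)$, Jensen's inequality gives
\[
    \log\int e^{-\sum_jU_j}\,d\mu\ge\log\int\prod_ju_j\,d\mu\ge\sum_j\int\log u_j\,d\mu.
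\]
Let $\eta_j^x$ be the law of $Y_j$ given $X=x$. By the Gibbs variational principle,
\[
    \log u_j(x)\ge-H(\eta_j^x\,|\,\eta_j)-\int U_j(x-y)\,d\eta_j^x(y).
\]
It remains to integrate with respect to $\mu$.
\end{proof}

\subsection{Quadratic tilts}\label{subsec:tilts}
Fix an even log-concave measure $\mu$ and matrices $N_1,\dots,N_m\succ0$. For an even convex function $U:\R^n\to[0,\infty)$ define
\begin{equation}\label{eq:G}
    \G(U)=\sup_{Q_1,\dots,Q_m\succeq0}\Big\{-\log\int e^{-U(x)-\frac12\sum_j\inner{Q_jx}{x}}\,d\mu(x)-\frac12\sum_j\tr(Q_jN_j)\Big\}.
\end{equation}
Taking all $Q_j=0$ shows that $\G(U)\ge-\log\int e^{-U}d\mu$. The use of an optimal Gaussian factor to control a covariance matrix is in the spirit of Bobkov's position \cite{Bobkov11}.

\begin{lemma}\label{lem:tilts}
The supremum in \eqref{eq:G} is attained, and $Q=\sum_jQ_j$ is the same for all maximizers. The probability measure $\pi_U$ proportional to $e^{-U(x)-\inner{Qx}{x}/2}\,d\mu(x)$ is even and log-concave, and
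\[
    \Cov(\pi_U)\preceq N_j\qquad\text{for every }j.
\]
Suppose moreover that $U_s(x)$ is continuously differentiable in a real parameter $s$, and that $U_s+|\partial_sU_s|=O(1+|x|^2)$ locally uniformly in $s$. Then $s\mapsto\G(U_s)$ is continuously differentiable, and
\begin{equation}\label{eq:envelope}
    \frac{d}{ds}\G(U_s)=\int\partial_sU_s\,d\pi_{U_s}.
\end{equation}
\end{lemma}

\begin{proof}
Restrict the integral in \eqref{eq:G} to a ball whose radius is a small multiple of $(1+\tr Q)^{-1/2}$. This shows that the first term is at most $\frac n2\log(1+\tr Q)+O(1)$, locally uniformly in $s$. Hence the maximizers exist and remain in a compact set. The first term is a strictly concave function of $Q$, since a nonzero quadratic form has positive variance. The second term is linear. Thus $Q$ is unique, and it depends continuously on $s$.

Replacing $Q_j$ by $Q_j+\tau R$ with $R\succeq0$ and differentiating at $\tau=0$ gives $\tr(R\Cov(\pi_U))\le\tr(RN_j)$. This is the covariance bound. Finally, \eqref{eq:envelope} is the envelope theorem of Danskin, as all maximizers yield the same derivative in $s$.
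\end{proof}

\subsection{Stochastic localization}\label{subsec:sl}
We use Eldan's process \cite{Eldan13} in the following form; see \cite{KLnotes}. Let $Z\sim\pi$ be log-concave, let $(B_t)$ be an independent Brownian motion, and set $\theta_t=tZ+B_t$. The law $\pi_t$ of $Z$ given $(\theta_u)_{u\le t}$ is proportional to
\[
    e^{\inner{\theta_t}{x}-t|x|^2/2}\,d\pi(x).
\]
By \cite{BL76}, it satisfies $\Var_{\pi_t}(g)\le t^{-1}\int|\nabla g|^2d\pi_t$. If $\Phi:\R^n\to\R^n$ is Lipschitz, then $M_t=\int\Phi\,d\pi_t$ is a martingale converging to $\Phi(Z)$ in $L^2$, and
\begin{equation}\label{eq:sl}
    dM_t=\Gamma_t\,dW_t,\qquad\Gamma_t=\int(\Phi(x)-M_t)\,x^\top d\pi_t(x),
\end{equation}
for a Brownian motion $(W_t)$. For fixed $t>0$, the vector $M_t$ is a smooth function of $\theta_t$ whose Jacobian matrix is $\Gamma_t$.

\section{\texorpdfstring{Proof of Theorem~\ref{thm:main}}{Proof of Theorem 1.1}}\label{sec:3}

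\subsection{The distance to a symmetric convex set}\label{subsec:distance}

\begin{proposition}\label{prop:distance}
Let $X\sim\mu$ be even, isotropic and log-concave, and let $A$ be a closed symmetric convex set with $\mu(A)=e^{-p}>0$. Then
\[
    \E\dist(X,A)^2\le Cp.
\]
\end{proposition}

\begin{proof}
Put $C_0=\log(4L\sqrt{2\pi e})\ge1$ and $b=e^{4C_0}$. Let $f=\frac12\dist(\cdot,A)^2$, and use \eqref{eq:G} with $m=1$ and $N_1=b\,\Id$. We estimate $g(\lambda)=\G(\lambda f)$ at $\lambda=1$ from both sides.

We start with the lower bound. The expression in \eqref{eq:G} is jointly concave in $(\lambda,Q)$, so $g$ is concave. For $\lambda=0$, Jensen's inequality bounds its first term by $\frac12\tr Q$. The maximizer is then $Q=0$, and so
\[
    g(0)=0,\qquad g'(0)=\E f(X).
\]
Fix $\lambda>0$ and write $\pi=\pi_{\lambda f}$. Using the maximizer for $\lambda$ as a competitor at $\lambda\pm s$, we obtain
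\[
    \liminf_{s\to0}\frac{g(\lambda+s)+g(\lambda-s)-2g(\lambda)}{s^2}
    \ge-\Var_\pi(f)\ge-C_Pb\int|\nabla f|^2\,d\pi=-2C_Pb\,g'(\lambda).
\]
Here we used Theorem~\ref{thm:kls} and Lemma~\ref{lem:tilts}. Thus $g(\lambda)+2C_Pb\int_0^\lambda g$ has nonnegative lower symmetric second derivative, and is therefore convex. Comparing its derivatives at $0$ and $1$, and using $g'(1)\le g(1)$, gives
\begin{equation}\label{eq:lower-g}
    \E f(X)\le(1+2C_Pb)\,g(1).
\end{equation}

For the upper bound, let $Z\sim\nu=\mu(\cdot\,|\,A)$. Let $E$ be spanned by the eigenvectors of $\Cov(\nu)$ with eigenvalue larger than $b$. Put $d=\dim E$, and let $\Sigma$ be the covariance of $P_EZ$ on $E$. We claim that
\begin{equation}\label{eq:large}
    d\le p,\qquad\tfrac12\log\det\Sigma\le2p.
\end{equation}
There is nothing to prove if $d=0$. Otherwise, let $\varphi$ and $\psi$ be the densities of $P_EX$ and $P_EZ$, so that $\psi\le e^p\varphi$. Log-concavity gives $\sqrt{\varphi(x)\varphi(0)}\le\varphi(x/2)$, and $\varphi(0)\ge(2\pi e)^{-d/2}$. Hence
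\[
    1=\Big(\int\psi\Big)^2\le e^p\sup\psi\,\Big(\int\sqrt\varphi\Big)^2
    \le e^p\cdot L^d(\det\Sigma)^{-1/2}\cdot4^d(2\pi e)^{d/2}.
\]
In other words, $\frac12\log\det\Sigma\le p+C_0d$. The left-hand side is at least $2C_0d$ by the choice of $b$. So $C_0d\le p$, and \eqref{eq:large} follows.

Now let $Y=P_E(Z+G)$ with $G$ an independent standard Gaussian vector. The vector $Z-Y$ is centered with covariance at most $b\,\Id$. By \eqref{eq:channel} and \eqref{eq:large}, we have $I(Z;Y)\le3p$. Since $f=0$ on $A$, Lemma~\ref{lem:translates} applied to $\nu$ gives, for every $Q\succeq0$,
\[
    -\log\int e^{-f-\inner{Qx}{x}/2}\,d\mu\le p-\log\int e^{-\inner{Qx}{x}/2}\,d\nu\le4p+\frac b2\tr Q.
\]
Thus $g(1)\le4p$, and we conclude by \eqref{eq:lower-g}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $A=\{F\le\E F(X)-t\}$, and assume that it has positive probability. Then $F\le\E F(X)-t+\dist(\cdot,A)$ everywhere. Taking expectations gives $t\le\E\dist(X,A)$, and Proposition~\ref{prop:distance} applies.
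\end{proof}

\subsection{Thin directions}\label{subsec:thin}
We next attach to each set a Euclidean structure in which it is thick. The point of the following proposition is the coefficient one on the right-hand side of (iii).

\begin{proposition}\label{prop:single}
There are absolute constants $\kappa\ge1$ and $\varepsilon_0\in(0,1]$ such that the following holds. Let $X\sim\mu$ be even, isotropic and log-concave, and let $A$ be a symmetric convex body. Then there are a matrix $N\succ0$ and a random vector $Y$, coupled with $X$, such that
\begin{enumerate}
    \item[(i)] $\E(X-Y)(X-Y)^\top=N$;
    \item[(ii)] $\kappa A$ carries an even log-concave measure with covariance at least $N$;
    \item[(iii)] $I(X;Y)+\varepsilon_0\,\E\dist_N(X-Y,\kappa A)^2\le\log(1/\mu(A))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C_1=\log(2L\sqrt{4\pi e})$ and $\kappa=e^{C_1+2}$. Write $\mu(A)=e^{-p}$ and $\nu=\mu(\cdot\,|\,A)$. Choose orthonormal coordinates in which $\Cov(\nu)$ is diagonal, with entries $\sigma_1^2\le\dots\le\sigma_n^2$. Let $d$ be the number of indices with $\sigma_i\le1/\kappa$, and let $E$ be the span of the first $d$ coordinate vectors. Define
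\[
    N=\operatorname{diag}\big(\min\{\kappa^2\sigma_i^2,1\}\big),\qquad Y=P_E(X+N^{1/2}G),
\]
where $G$ is an independent standard Gaussian vector. Then (i) holds, and (ii) holds for the image of $\nu$ under $x\mapsto\kappa x$. If $d=0$, then $Y=0$ and $N=\Id$, so (iii) follows from Proposition~\ref{prop:distance} once $\varepsilon_0$ is small enough. We assume from now on that $d\ge1$.

Set $T=\sum_{i\le d}\log(1/\sigma_i)$ and $q=p-T+C_1d$. By \eqref{eq:channel},
\begin{equation}\label{eq:info}
    I(X;Y)\le\frac12\sum_{i\le d}\log\frac{2}{\kappa^2\sigma_i^2}\le T-d\log\kappa+d.
\end{equation}
We will bound the distance term in (iii) by a multiple of $q+d$. Consider
\[
    A'=A\cap\Big\{x:\sum_{i\le d}x_i^2/\sigma_i^2\le2d\Big\}.
\]
Markov's inequality under $\nu$ gives $\mu(A')\ge e^{-p}/2$. The projection $P_EA'$ lies in an ellipsoid of volume at most $(4\pi e)^{d/2}e^{-T}$.

For a convex set $B$ and $z\in E$, let $g_B(z)$ be the integral of the density of $\mu$ over $B\cap(z+E^\perp)$. Theorem~\ref{thm:slicing}, applied to the marginal of $\mu$ on $E$, gives $g_B\le L^d$. The function $g_{A'}$ is even and log-concave, so
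\begin{equation}\label{eq:section}
    g_{A'}(0)\ge\frac{\mu(A')}{|P_EA'|}\ge\frac{e^{T-p}}{2(4\pi e)^{d/2}}\ge e^{-q}L^d.
\end{equation}
In particular, $q\ge0$.

Let $\delta^2=\E\dist(X,A')^2$, and put
\[
    B=A'+\sqrt2\,\delta B_2^n,\qquad B'=\frac{A'+B}{2}=A'+\frac{\delta}{\sqrt2}B_2^n.
\]
Then $\mu(B)\ge1/2$. The Pr\'ekopa--Leindler inequality on the fibers, together with \eqref{eq:section} and $g_B\le L^d$, yields
\[
    g_{B'}(z/2)\ge\sqrt{g_{A'}(0)\,g_B(z)}\ge e^{-q/2}g_B(z)\qquad(z\in E).
\]
Integrating over $z$, we find $\mu(B')\ge2^{-d-1}e^{-q/2}$. Since $\dist(\cdot,A')\le\dist(\cdot,B')+\delta/\sqrt2$, Proposition~\ref{prop:distance} applied to $B'$ shows that
\[
    \delta\le C\sqrt{q+d}+\frac{\delta}{\sqrt2},\qquad\text{and hence}\qquad\delta^2\le C(q+d).
\]

Let $a$ be the point of $A'$ nearest to $X$. Then $a\in\kappa A$ and $|P_Ea|_N^2\le2d$. Therefore
\[
    |X-Y-a|_N^2=|P_{E^\perp}(X-a)|^2+|N^{1/2}P_EG+P_Ea|_N^2\le|X-a|^2+2|P_EG|^2+4d.
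\]
It follows that $\E\dist_N(X-Y,\kappa A)^2\le\delta^2+6d\le C_2(q+d)$. If $\varepsilon_0\le1/C_2$, then by \eqref{eq:info} the left-hand side of (iii) is at most
\[
    T-d\log\kappa+d+q+d=p+(C_1+2-\log\kappa)\,d=p.\qedhere
\]
\end{proof}

\subsection{The estimate for normal vectors}\label{subsec:normal}
We now prove \eqref{eq:key-intro}. Throughout this subsection, $A$ is a symmetric convex body carrying an even log-concave measure $\nu$ with $\Cov(\nu)\succeq\Id$. Let
\[
    \Lambda(\theta)=\log\int e^{\inner\theta x}\,d\nu(x).
\]
Then $0\le\Lambda\le h_A$. The gradient and Hessian of $\Lambda$ at $\theta$ are the mean and covariance of the measure $\nu_\theta=e^{\inner{\theta}{\cdot}-\Lambda(\theta)}\nu$, and both are bounded. The link between these covariances and the isotropic constant goes back to Klartag \cite{Klartag06}.

\begin{lemma}\label{lem:hessian}
Let $c_1=(2\pi e^3L^2)^{-1}$. For every $\theta\in\R^n$, at most $h_A(\theta)$ eigenvalues of $\nabla^2\Lambda(\theta)$ are smaller than $c_1$. Consequently, for every $n\times n$ matrix $\Gamma$,
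\begin{equation}\label{eq:hessian}
    \tr\big(\nabla^2\Lambda(\theta)\,\Gamma\Gamma^\top\big)\ge c_1\big(\|\Gamma\|_{\HS}^2-h_A(\theta)\|\Gamma\|_{\op}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be the span of the corresponding eigenvectors, and let $d=\dim E$. The marginal of $\nu_\theta$ on $E$ has entropy at most $\frac d2\log(2\pi ec_1)$. The marginal of $\nu$ on $E$ has density at most $L^d$, by Theorem~\ref{thm:slicing}. Relative entropy decreases under projection, so
\[
    H(\nu_\theta\,|\,\nu)\ge-\frac d2\log(2\pi ec_1)-d\log L=d.
\]
On the other hand, $H(\nu_\theta\,|\,\nu)=\inner{\theta}{\nabla\Lambda(\theta)}-\Lambda(\theta)\le h_A(\theta)$, because $\nabla\Lambda(\theta)\in A$. Finally, \eqref{eq:hessian} follows from $\nabla^2\Lambda(\theta)\succeq c_1(\Id-P_E)$.
\end{proof}

\begin{proposition}\label{prop:normal}
Let $r,\lambda>0$ and $f=\frac12\dist(\cdot,rA)^2$. Let $\pi$ have density proportional to $e^{-\lambda f}w$, where $w$ is even, integrable and log-concave. If $\Cov(\pi)\preceq\Id$, then
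\[
    \int f\,d\pi\le C_3(1+\lambda)^{-1/3}\int h_A(\nabla f)\,d\pi.
\]
\end{proposition}

\begin{proof}
Let $Z\sim\pi$ and $D=\nabla f(Z)$. Apply \eqref{eq:sl} with $\Phi=\nabla f$. Since $\pi$ is even and $\Phi$ is odd, $M_0=0$. Put
\[
    v(t)=\E|M_t|^2,\qquad\text{so that}\qquad v'(t)=\E\|\Gamma_t\|_{\HS}^2,\quad v(\infty)=\E|D|^2=2\int f\,d\pi.
\]

We first show that at most half of the variance is produced at small times. As in \cite{KP23}, we apply the Poincar\'e inequality to the observation $\theta_t$. This vector is log-concave, and its covariance is at most $(t^2+t)\Id$. Theorem~\ref{thm:kls}, applied to each coordinate of $M_t$, gives
\[
    v(t)\le2C_P\,t\,v'(t)\qquad(0<t\le1).
\]
So $t^{-1/(2C_P)}v(t)$ is nondecreasing on $(0,1]$. For $t_0=4^{-C_P}$ we obtain
\begin{equation}\label{eq:early}
    v(t_0)\le\tfrac12v(1)\le\tfrac12\E|D|^2.
\end{equation}

Next we bound the operator norm of $\Gamma_t$. Under $\pi_t$, the covariance of $x$ is at most $t^{-1}\Id$. The same bound holds for the covariance of the $1$-Lipschitz map $\nabla f$. The latter is also at most $\lambda^{-1}\Id$, because Lemma~\ref{lem:bl} applies to $\pi_t$. By the Cauchy--Schwarz inequality, almost surely
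\[
    \|\Gamma_t\|_{\op}^2\le\beta(t):=\frac{1}{t\max\{t,\lambda\}}.
\]
Set
\[
    \alpha=\int_{t_0}^\infty\beta(t)\,dt\le C\,\frac{\log(e+\lambda)}{1+\lambda}\le C(1+\lambda)^{-2/3}.
\]

Fix $s>0$. Jensen's inequality gives $\E h_A(M_t)\le\E h_A(D)$. By It\^o's formula and \eqref{eq:hessian},
\[
    \frac{d}{dt}\E\Lambda(sM_t)=\frac{s^2}{2}\,\E\tr\big(\nabla^2\Lambda(sM_t)\Gamma_t\Gamma_t^\top\big)
    \ge\frac{c_1s^2}{2}\Big(v'(t)-s\,\beta(t)\,\E h_A(D)\Big).
\]
Integrate from $t_0$ to infinity. Using $0\le\Lambda\le h_A$ and \eqref{eq:early}, we get
\[
    s\,\E h_A(D)\ge\frac{c_1s^2}{2}\Big(\frac12\E|D|^2-s\alpha\,\E h_A(D)\Big).
\]
Equivalently,
\[
    \int f\,d\pi\le\Big(\frac{2}{c_1s}+s\alpha\Big)\E h_A(D).
\]
The choice $s=\alpha^{-1/2}$ finishes the proof.
\end{proof}

\subsection{From soft to hard constraints and completion of the proof}\label{subsec:hard}

\begin{proposition}\label{prop:hard}
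Let $X\sim\mu$ be even and log-concave. For $1\le j\le m$, let $A_j$ be a symmetric convex body carrying an even log-concave measure with covariance at least $N_j\succ0$. Let $Y_j$ be coupled with $X$ so that $\E(X-Y_j)(X-Y_j)^\top\preceq N_j$. Then, for every $\varepsilon\in(0,1]$,
\[
    -\log\mu\Big(C\log(e/\varepsilon)\cdot\bigcap_{j=1}^mA_j\Big)
    \le\sum_{j=1}^m\Big(I(X;Y_j)+\varepsilon\,\E\dist_{N_j}(X-Y_j,A_j)^2\Big).
\]
\end{proposition}

\begin{proof}
Put $f_{j,r}=\frac12\dist_{N_j}(\cdot,rA_j)^2$. For $\lambda\ge2\varepsilon$ define
\[
    r(\lambda)=1+C_3\int_{2\varepsilon}^\lambda\frac{du}{u(1+u)^{1/3}},
    \qquad
    U_\lambda=\lambda\sum_{j=1}^mf_{j,r(\lambda)}.
\]
Then $R:=r(\infty)\le C\log(e/\varepsilon)$. Let $\G$ be the functional \eqref{eq:G} associated with $N_1,\dots,N_m$.

We first bound $\G(U_{2\varepsilon})$. Given $Q_1,\dots,Q_m\succeq0$, apply Lemma~\ref{lem:translates} to the functions
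\[
    x\mapsto\varepsilon\dist_{N_j}(x,A_j)^2+\tfrac12\inner{Q_jx}{x}.
\]
The quadratic part of the $j$-th function contributes at most $\frac12\tr(Q_jN_j)$, which cancels the penalty in \eqref{eq:G}. Thus
\begin{equation}\label{eq:start}
    \G(U_{2\varepsilon})\le\sum_{j=1}^m\Big(I(X;Y_j)+\varepsilon\,\E\dist_{N_j}(X-Y_j,A_j)^2\Big).
\end{equation}

We next show that $\G(U_\lambda)$ is nonincreasing. Fix $\lambda$, and write $r=r(\lambda)$ and $\pi=\pi_{U_\lambda}$. By \eqref{eq:envelope},
\begin{equation}\label{eq:derivative}
    \frac{d}{d\lambda}\G(U_\lambda)=\sum_{j=1}^m\Big(\int f_{j,r}\,d\pi+C_3(1+\lambda)^{-1/3}\int\partial_rf_{j,r}\,d\pi\Big).
\end{equation}
Fix $j$ and make the change of variables $x\mapsto N_j^{-1/2}x$. Then $f_{j,r}$ becomes half a squared Euclidean distance, and the image of $A_j$ carries an even log-concave measure with covariance at least $\Id$. The image of $\pi$ has covariance at most $\Id$, by Lemma~\ref{lem:tilts}. Its density has the form required in Proposition~\ref{prop:normal}, where $w$ collects the density of $\mu$, the Gaussian factor and the other $m-1$ weights. That proposition and \eqref{eq:dr} show that the $j$-th term of \eqref{eq:derivative} is nonpositive.

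Finally, $f_{j,r(\lambda)}\ge f_{j,R}$, and hence
\[
    \G(U_{2\varepsilon})\ge\G(U_\lambda)\ge-\log\int\exp\Big(-\lambda\sum_jf_{j,R}\Big)\,d\mu.
\]
As $\lambda\to\infty$, the right-hand side tends to $-\log\mu(R\cdot\bigcap_jA_j)$. Together with \eqref{eq:start}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After passing to the linear span of the support of $\mu$, we may assume that $\mu$ has a density. The statement is invariant under linear maps, so we may also assume that $\mu$ is isotropic. There is nothing to prove if some $\mu(A_j)$ vanishes. Boundaries of convex sets have measure zero, so we may take the sets to be closed. By intersecting them with large balls and passing to the limit, we may assume that each $A_j$ is a symmetric convex body.

Let $N_j$ and $Y_j$ be given by Proposition~\ref{prop:single} for the set $A_j$. By (i) and (ii), Proposition~\ref{prop:hard} applies to the bodies $\kappa A_j$, with $\varepsilon=\varepsilon_0$. By (iii), it gives
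\[
    -\log\mu\Big(C\kappa\log(e/\varepsilon_0)\cdot\bigcap_{j=1}^mA_j\Big)\le\sum_{j=1}^m\log\frac{1}{\mu(A_j)}.
\]
Since $\kappa$ and $\varepsilon_0$ are absolute constants, this is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norms}]
We have $\PP(\|X\|_j\le3)\ge2/3$. Borell's lemma (see \cite{BGVV14}) then gives, for $t\ge1$,
\[
    \PP(\|X\|_j\le Ct)\ge1-\tfrac12e^{-t}\ge\exp(-e^{-t}).
\]
Theorem~\ref{thm:main} yields the first assertion. For $t=\log(e+m/n)$, the resulting probability is at least $e^{-n}$. If $X$ is isotropic, its density is at most $L^n$, so $\PP(|X|\le c\sqrt n)\le e^{-2n}$ for a small absolute constant $c$. This proves the second assertion.
\end{proof}

\section{Remarks on the dilation and on the role of symmetry}\label{sec:4}

The constant in Theorem~\ref{thm:main} cannot be taken equal to one. Let $\mu$ be uniform on the square $\{|x_1|+|x_2|\le1\}$, and let $A_j=\{|x_j|\le1/2\}$ for $j=1,2$. Then
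\[
    \mu(A_1\cap A_2)=\frac12<\frac9{16}=\mu(A_1)\mu(A_2).
\]

Because the right-hand side of \eqref{eq:main} is an exact product, the theorem passes to functions. Let $F_1,\dots,F_m$ be nonnegative even Borel functions with convex superlevel sets, for instance even log-concave functions. Writing each $F_j$ as an integral of indicators of these sets gives
\[
    \int\prod_{j=1}^mF_j(x/C)\,d\mu(x)\ge\prod_{j=1}^m\int F_j\,d\mu.
\]

The proof also describes the measure of a single set. Let $X\sim\mu$ be even, isotropic and log-concave, and suppose that the symmetric convex body $A$ carries an even isotropic log-concave measure, possibly unrelated to $\mu$. Proposition~\ref{prop:distance}, and Proposition~\ref{prop:hard} with $m=1$ and $Y_1=0$, give
\[
    c\,\E\dist(X,CA)^2\le\log\frac{1}{\mu(CA)}\le\E\dist(X,A)^2.
\]
For such sets, the small-ball exponent is therefore the mean squared distance, up to constants and a bounded dilation. For descriptions of Gaussian small-ball probabilities, see \cite{KuelbsLi93,Mourtada26}.

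Without any symmetry we obtain a weaker statement. Let $\mu$ be an arbitrary log-concave measure, and let $A_1,\dots,A_m$ be arbitrary convex sets. If $X$ and $X'$ are independent with law $\mu$, then $X-X'$ is even and log-concave, and $\PP(X-X'\in A_j-A_j)\ge\mu(A_j)^2$. Applying Theorem~\ref{thm:main} to $X-X'$ and conditioning on $X'$, we get
\[
    \sup_{x\in\R^n}\mu\Big(x+C\cdot\bigcap_{j=1}^m(A_j-A_j)\Big)\ge\prod_{j=1}^m\mu(A_j)^2.
\]
We have not been able to avoid the symmetrization. Evenness is used in Lemma~\ref{lem:translates} to move all the translates back to the origin, and in Proposition~\ref{prop:normal} to ensure that each normal vector has mean zero. The Gaussian result of \cite{NT25} suggests that a condition on barycenters should suffice.

\begin{conjecture}
There is an absolute constant $C$ such that the following holds. Let $\mu$ be a centered log-concave probability measure on $\R^n$, and let $A_1,\dots,A_m$ be convex sets with $\int_{A_j}x\,d\mu(x)=0$ for every $j$. Then
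\[
    \mu\Big(C\cdot\bigcap_{j=1}^mA_j\Big)\ge\prod_{j=1}^m\mu(A_j).
\]
\end{conjecture}

\end{document}
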